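\documentclass[11pt]{amsart}
\usepackage{fullpage,cite,hyperref,enumitem}
\usepackage{amssymb,amsmath,amsthm,mathtools}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem*{rmks}{Remarks}
\newtheorem*{open}{Open problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Int}{int}
\newcommand{\ph}{\varphi}
\newcommand{\epsi}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\md}{\mathrm{mod}}

\begin{document}
\title{Untying high-dimensional knots at polynomial cost}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  Let $M$ be a closed manifold and let $n \geq \max\{5,\dim M+3\}$.  We show that
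  two isotopic embeddings of $M$ in $\RR^n$ whose bilipschitz constants and second
  derivatives are at most $L$ are related by an ambient isotopy whose first and
  second derivatives are at most $L^p$, where $p$ depends only on $M$ and $n$.
  This answers a question of Manin, and gives the analogue for embeddings of his
  theorem, conjectured by Gromov, that Lipschitz homotopies in simply connected
  spaces have polynomial size.  In codimension two there is in general no
  computable bound.  Along the way we extend Manin's theorem to targets which are
  themselves allowed to have polynomial complexity.
\end{abstract}
\maketitle

\section{Introduction}

In 1962, Haefliger \cite{Hae} found that a smooth $3$-sphere can be knotted in
$\RR^6$.  Within a decade, his work and that of Levine, Browder, Casson, Sullivan
and Wall had reduced the study of embeddings in codimension at least three to
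homotopy theory; see \cite[Ch.~11]{Wall}.  The reduction passes through
transversality, surgery and the $h$-cobordism theorem, and an isotopy obtained in
this way is hard to picture.  Suppose that a manifold is embedded with some definite
thickness, and that the theory tells us it is unknotted.  How thin must it become,
and how far must it be stretched, while we untie it?

In low codimension the answer is very bad.  Nabutovsky \cite{Nab} showed that there
is no computable bound for thick hyperspheres.  Nabutovsky and Weinberger
\cite{NWknot} showed that triviality of high-dimensional knots of codimension two is
undecidable, which rules out a computable bound there as well.  Both results rest on
fundamental groups.  In codimension three the complement of an embedding is simply
connected by general position, and one can hope for much more.

The corresponding hope for maps was expressed by Gromov \cite{GrQHT}.  After partial
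results such as those of \cite{CDMW}, it was confirmed by Manin \cite{Man}: homotopic
$L$-Lipschitz maps from a finite complex to a simply connected finite complex have a
homotopy whose Lipschitz constant is polynomial in $L$.  A stated purpose of that
work was to estimate the solutions of problems in geometric topology, and
\cite[\S1.7]{Man} asks specifically for a bound on the complexity of an isotopy
between two isotopic embeddings.  The question appears again in the introduction of
\cite{KKM}.  In this paper we show that the bound is polynomial.

\subsection{The isotopy problem}

Fix a closed Riemannian manifold $M$.  It need not be connected, simply connected or
orientable, and its components may have different dimensions; write $m$ for the
largest.  A smooth embedding $f:M \to \RR^n$ has \emph{complexity at most $L$},
where $L \geq 2$, if
$$\lvert f \rvert,\ \lvert \nabla f \rvert,\ \lvert \nabla^2 f \rvert \leq L
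\qquad\text{and}\qquad \min\{1,d(x,y)\} \leq L\lvert f(x)-f(y) \rvert.$$
Such an embedding has a tubular neighborhood whose radius is at least a fixed
negative power of $L$.

\begin{thmA} \label{thm:A}
  Suppose $n \geq m+3$ and $n \geq 5$.  There is a constant $p=p(M,n)$ with the
  following property.  If $f_0,f_1:M \to \RR^n$ are smoothly isotopic embeddings of
  complexity at most $L$, then there is an isotopy $\Phi_t$ of $\RR^n$, supported in
  the ball of radius $L^p$, such that $\Phi_0=\id$, $\Phi_1 \circ f_0=f_1$, and all
  first and second derivatives of $(x,t) \mapsto \Phi_t(x)$ and
  $(x,t) \mapsto \Phi_t^{-1}(x)$ are at most $L^p$.
\end{thmA}

In particular, $f_0$ and $f_1$ are joined by a path of polynomial length through
embeddings of polynomial complexity.  The exponent does not depend on the isotopy
class, and there is no restriction to the metastable range $2n>3(m+1)$.  The
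condition $n \geq 5$ only excludes finite sets and curves in $\RR^4$.

Because the isotopy is ambient, it also controls objects in the complement.

\begin{cor} \label{cor:discs}
  Let $f$ be a link of spheres in $\RR^n$, $n \geq 5$, of codimension at least $3$
  and complexity at most $L$.  If $f$ is trivial, then it extends to an embedding of
  a union of discs of complexity at most $L^p$.  If $f$ is split, then it is split by
  a sphere of complexity at most $L^p$.  Here $p$ depends only on the dimensions and
  the number of components.
\end{cor}

This is false for classical knots.  Although unknots in $\RR^3$ can be untied by
polynomially many Reidemeister moves \cite{Lac}, a thick unknot may bound only
embedded discs of exponential area \cite{HLT}.

Earlier quantitative work on high-dimensional embeddings concerns other questions.
Gromov \cite{GrHED} bounded the number of isotopy classes of bilipschitz embeddings
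in the metastable range.  Gromov and Guth \cite{GG} and Freedman and Krushkal
\cite{FK} studied how thickly a complex can be embedded, and Komendarczyk, Koytcheff
and Manin \cite{KKM} related thickness to Milnor invariants.  The result closest to
Theorem \ref{thm:A} is due to Nabutovsky and Weinberger \cite{NWalg}: for simply
connected manifolds in codimension at least three, each isotopy class can be
recognized by an algorithm.  Exhaustive search turns this into a computable bound.
Outside the range $n \geq 2m+2$ of general position, I know of no explicit bound in
the literature.

\subsection{Varying the target}

To compare two embeddings we have to map one complement into the other.  The
constants in \cite{Man} depend on the target in an uncontrolled way, whereas our
targets change with $L$, and may run through infinitely many rational homotopy
types.  We therefore need a uniform version of Manin's theorem.

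\begin{thmA} \label{thm:B}
  For every finite complex $X$ and every $d$ there is a $p$ with the following
  property.  Let $L \geq 2$, and let $Y$ be a connected simplicial complex of
  dimension at most $d$ with at most $L$ simplices.  Suppose that
  \begin{enumerate}[label={(\roman*)}]
  \item every edge loop of length $\ell$ bounds an $L\ell$-Lipschitz disc;
  \item $C_*(Y;\ZZ)$ is chain homotopy equivalent to a free complex of total rank at
    most $d$, and the differential of that complex, the two chain maps and the two
    chain homotopies are given by matrices with entries bounded by $L$.
  \end{enumerate}
  Then any two homotopic $L$-Lipschitz maps $X \to Y$ have an $L^p$-Lipschitz
  homotopy.
\end{thmA}

Thus, for targets with homology of bounded rank, polynomial control of loops and of
chains gives polynomial control of all homotopies.  Some hypothesis like (ii) is
natural in view of the exponential examples of \cite{FFWZ}.

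\subsection{The method}

The outline is the classical one, which also underlies \cite{NWalg}.  We first find
a homotopy equivalence between the complements, then a framed cobordism between them,
and then we improve the cobordism by surgery.  There are three obstacles to doing this
with polynomial bounds.

First, the isotopy extension theorem is unavailable, since the flow of an
$L$-Lipschitz vector field may have distortion $e^L$.  For a similar reason we cannot
cancel polynomially many handles one after another.  Every geometric construction
must consist of a bounded number of rounds, each of which is a family of disjoint
explicit moves.

Second, the existence of a homotopy equivalence is a nonlinear Diophantine problem,
and the smallest solution of such a problem can be huge.  What saves us is that a map
between complements is determined on homology by its boundary values.  So the
problem is an orbit problem for a unipotent group, and it can be solved by a bounded
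number of linear systems.  Related arguments for a fixed target appear in \cite{MW}.

Third, the cobordism has a signature and a Whitehead torsion, represented by matrices
of very large size.  We make no attempt to simplify these matrices.  We only move the
handles which carry them into a small ball $\beta$, far from the embeddings.  The
result is an embedding $\Psi:\RR^n \setminus \beta \to \RR^n$ which is the identity
near infinity and takes $f_1$ to $f_0$.  This is enough: if $\sigma_t$ slides $f_1$
into the region where $\Psi$ is the identity, then the commutator
$\sigma_t^{-1}\Psi\sigma_t\Psi^{-1}$ is the isotopy we want.

\subsection{What remains open}

Our proof gives no useful value of $p$.  It needs the bound on second derivatives,
so it says nothing about embeddings which are merely bilipschitz.  It also does not
address the other half of the problem in \cite[\S1.7]{Man}, which asks for a sharp
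count of isotopy classes.
\begin{open}
  Does Theorem \ref{thm:A} hold in every simply connected ambient manifold?  Does it
  hold for families of embeddings parametrized by a sphere?
\end{open}

\subsection{Structure of the paper}

Section \ref{S:geom} sets up a language for polynomial bounds and collects the
differential topology we need.  Section \ref{S:htpy} develops the homotopy theory.
In Section \ref{S:compare} we construct a controlled cobordism between the
complements, and in Section \ref{S:surgery} we perform surgery on it.  The theorems
stated above are deduced in Section \ref{S:apps}.

\section{Geometric preliminaries} \label{S:geom}

\subsection{Moderate objects}

We argue with sequences, which spares us from tracking exponents.  Fix a sequence
$L_i \geq 2$ and a nonprincipal ultrafilter on the indices.  From now on, every object
not described as \emph{fixed} is a sequence of objects indexed by $i$, and every
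assertion is made for a set of indices in the ultrafilter.  We usually omit the index.
A quantity is \emph{bounded} if it is at most a constant, \emph{moderate} if it is at
most $L_i^p$ for a constant $p$, and \emph{appreciable} if its reciprocal is moderate.
(This terminology is adapted from nonstandard analysis and from Colombeau's
generalized functions.)  Dimensions are always bounded.  If an estimate by $L^p$ fails
for every $p$, we can choose the $i$th example to violate it for $p=i$.  So to prove a
polynomial estimate, it is enough to show that moderate data have a moderate solution.

A \emph{moderate complex} is a simplicial complex with moderately many simplices and
the standard simplexwise metric.  Maps and homotopies are moderate if their Lipschitz
constants are.  They have moderate simplicial approximations \cite[Prop.~2.1]{Man}.
Using only moderate maps and homotopies, we define the groups $\pi_j^{\md}$ and the
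notions of a \emph{moderately $d$-connected} space or map.

Such properties are automatically uniform.  For example, suppose $\pi_j^{\md}(Y)=0$,
and consider a family of maps $S^j \to Y$ with a common moderate Lipschitz constant.
For each $i$, choose a member whose best nullhomotopy is nearly the worst in the
family.  This is a moderate map, so the whole family has nullhomotopies with a common
moderate bound.  We can therefore carry out inductions over the skeleta of a moderate
complex.  In particular, a moderately $d$-connected map of moderate complexes is
$d$-connected.

A \emph{moderate manifold} is a compact Riemannian manifold with moderate volume,
appreciable injectivity radius and a product collar of appreciable width, such that
each covariant derivative of the curvature is moderate.  Corners are treated in the
usual way.  A smooth map is moderate if each of its derivatives is.  It is a
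\emph{moderate embedding} if in addition it shrinks the distance $\min\{1,d(x,y)\}$ by
at most a moderate factor, and a \emph{moderate immersion} if its derivative has a
moderate left inverse.  We do not distinguish moderately diffeomorphic metrics.
Spheres, discs and handles are kept at an appreciable distance from the boundary of the
ambient manifold.

The following operations take moderate data to moderate data: mollification at an
appreciable scale; the inverse function theorem; forming tubular neighborhoods and
collars of appreciable width; gluing and rounding corners; and parallel transport for
a metric connection.  In each case the derivatives of the output are bounded by
polynomials in the derivatives of the input and in reciprocals of appreciable
quantities.  In particular, moderate Lipschitz maps can be smoothed.  After a moderate
rescaling, a moderate manifold has bounded geometry to any given order, so it is
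covered by boundedly many families of disjoint coordinate balls.  Hence it embeds
moderately in a Euclidean space of bounded dimension, and is moderately homotopy
equivalent to a moderate complex.

We use two kinds of moderate ambient isotopy.
\begin{enumerate}[leftmargin=*,label={(\alph*)}]
\item \emph{Perturbations.}  For a moderate embedding there is an appreciable $\epsi$
  such that any moderate perturbation of $C^1$ size less than $\epsi$ is covered by a
  moderate ambient isotopy.  To see this, extend the displacement over a tubular
  neighborhood with a cutoff.
\item \emph{Pushes.}  Suppose $Q \times [0,1]$ is moderately embedded, and
  $\tau:Q \to (0,1]$ is a moderate function with appreciable values which equals $1$
  near $\partial Q$.  Prolong each segment $x \times [0,1]$ slightly, move it by an
  explicit increasing map which takes $[0,1]$ to $[0,\tau(x)]$, and cut off in the
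  normal directions.  This is a moderate ambient isotopy, supported near the region
  swept out.  In the same way we can shrink a ball or a tube, drag a small ball along
  an embedded arc, or push across an embedded half-disc.
\end{enumerate}

\subsection{Transversality and handles}

A map is \emph{moderately transverse} to a submanifold if, for some appreciable
$\eta$, the normal component of its derivative has a right inverse of norm at most
$1/\eta$ at all points mapped within $\eta$ of the submanifold.  When dimensions forbid
intersections, this means that the image stays an appreciable distance away.

We use the following consequence of Yomdin's quantitative Sard theorem \cite{Yom}.
Given $a$ and $b$, there are constants $k$, $C$ and $\delta>0$ with this property.  If
$\ph:B^a \to \RR^b$ has $C^k$ norm at most $1$, and $\Sigma$ is the set of points
where $d\ph$ has no right inverse of norm less than $1/\eta$, then the
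$\eta$-neighborhood of $\ph(\Sigma)$ has measure at most $C\eta^\delta$.

\begin{lem}[General position] \label{lem:gp}
  By a moderate perturbation smaller in $C^1$ than any given appreciable number, a
  moderate map $u:X \to N$ can be made moderately transverse to a given moderate
  submanifold.  If $2\dim X \leq \dim N$, it can be made a moderate immersion; more
  generally, this holds for all members of a moderate one-parameter family if
  $2\dim X<\dim N$.  A moderate immersion can be made moderately self-transverse, on
  the boundary as well as the interior.  The perturbation can be omitted on a region
  near which the conclusion already holds.
\end{lem}
\begin{proof}
  Embed $X$ and $N$ in Euclidean spaces, add to $u$ a polynomial $b$ of fixed degree
  (times a cutoff, in the relative case), and retract to $N$.  Each assertion says
  that some map $F(\cdot,b)$ is transverse to a submanifold $S$.  Here $F$ is the
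  perturbed map, its derivative on unit vectors, or its value on a tuple of points.
  In the last case we need only consider points at appreciable mutual distances, since
  a moderate immersion is an embedding at an appreciable scale.  In each case
  $\partial F/\partial b$ is onto the normal space of $S$ with a moderate right
  inverse.  So $F^{-1}(S)$ is covered by moderately many charts in which the
  projection to the space of $b$'s has $C^k$ norm at most $1$.  By Yomdin's theorem,
  for a small appreciable $\eta$, any given ball of appreciable radius contains a $b$
  which is not within $\eta$ of an $\eta$-critical value of the projection.  For this
  $b$, the map $F(\cdot,b)$ is moderately transverse to $S$.
\end{proof}

A \emph{layer} of handles is a family of moderately many handles attached along a
moderate embedding of the disjoint union of their attaching regions.

\begin{lem} \label{lem:handles}
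  A moderate cobordism $W$ from $C$ to $C'$, which is a product along the boundary, is
  moderately diffeomorphic to $C \times [0,1]$ with boundedly many layers of handles
  attached.  Any such presentation can be rearranged, without changing the indices,
  so that there is one layer for each index and the indices increase.
\end{lem}
\begin{proof}
  Rescale $W$ to have bounded geometry to a high order, taking the product part of the
  boundary to have unit length.  Choose a moderate function $h:W \to [0,1]$, bounded
  to that order, which is $0$ on $C$, $1$ on $C'$, and standard near $\partial W$.
  Cover the rest of $W$ by boundedly many families of disjoint balls.  As in
  \cite{Don}, treat the families in turn, adding to $h$ on each ball a linear function
  times a cutoff.  By Yomdin's theorem we can achieve
  $\lvert\nabla h\rvert+\lvert\det\nabla^2h\rvert \geq c$ on the balls of one family,
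  with $c>0$ independent of $i$, by a perturbation too small to undo the earlier steps.

  Now the critical points have disjoint Morse charts of uniform size, and we can move
  the critical values into a fixed finite set.  Outside these charts the gradient is
  bounded below, so the handle presentation is obtained by following a vector field
  with bounded first derivatives for a bounded time.  The first derivatives of this
  flow are bounded.  Its higher derivatives solve linear equations with bounded
  coefficients and moderate inhomogeneous terms, so they are moderate.

  If handles of index $q$ are attached after handles of index $q' \geq q$, then a
  perturbation moves their attaching spheres an appreciable distance from the earlier
  belt spheres.  After thinning the later handles, a radial push moves them off the
  earlier ones.  Boundedly many such steps sort the layers.
\end{proof}

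\subsection{The Whitney trick and engulfing}

\begin{lem} \label{lem:Whitney}
  Let $N$ be a moderate $2r$-manifold, $r \geq 3$, which is moderately simply
  connected.
  \begin{enumerate}[label={(\roman*)}]
  \item A moderate map from a union of $r$-spheres to $N$, under which distinct spheres
    have intersection number zero, is homotopic to a moderate embedding.
  \item Let $(e_l)$ and $(e'_l)$ be two moderately embedded families of disjoint
    $r$-spheres with $e_l \cdot e'_{l'}=\delta_{ll'}$.  A moderate diffeomorphism of
    $N$, equal to the identity near $\partial N$, makes the first family moderately
    transverse to the second, with exactly $\delta_{ll'}$ points in
    $e_l \cap e'_{l'}$.
  \end{enumerate}
\end{lem}
\begin{proof}
  General position leaves moderately many double points.  In (i), add small kinks to
  make each self-intersection number zero.  Pair off the unwanted points, and carry out
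  the construction of \cite[Thm.~6.6]{Mil} for all pairs at once.  Since $r \geq 3$,
  the Whitney arcs can be chosen disjoint.  The Whitney circles are moderately
  nullhomotopic, and by Lemma \ref{lem:gp} they bound disjoint moderately embedded
  discs which otherwise miss the spheres.  Framing a disc amounts to contracting a
  moderate loop in the fixed simply connected manifold $V_{r-1}(\RR^{2r-2})$, which can
  be done moderately.  We obtain disjoint moderately embedded copies of the standard
  model, and perform the standard move in each.
\end{proof}

Now let $C \subset \RR^n$, $n \geq 5$, be a moderate domain which is moderately simply
connected.  A subset \emph{can be engulfed} if, for any round ball
$\beta \subset \Int C$ of appreciable radius, it is carried into $\beta$ by a moderate
diffeomorphism of $C$ which is the identity near $\partial C$.  A moderately embedded
union of balls can be engulfed: shrink the balls and drag them along disjoint arcs.

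The next lemma is a controlled form of the arguments of Penrose, Whitehead and Zeeman
\cite{PWZ} and of Zeeman's piping \cite{Zee}.

\begin{lem} \label{lem:engulf}
  Let $D$ be a union of moderately many $(k+1)$-discs, and let $u:D \to C$ be a
  moderate map which restricts to a moderate embedding of $\partial D$, with image $K$.
  \begin{enumerate}[label={(\roman*)}]
  \item If $2k+2 \leq n$, then $u$ is moderately homotopic rel $\partial D$ to a
    moderate embedding.
  \item If $2k+1=n$, then $K$ can be engulfed.
  \end{enumerate}
\end{lem}
\begin{proof}
  We may perturb $u$ freely, since a small perturbation of $K$ is ambient.  If
  $2k+2<n$, Lemma \ref{lem:gp} finishes the proof.  In the remaining cases
  $k \geq 2$, and we use the following operation, called a \emph{cut}.

  Suppose $u$ is a self-transverse immersion without triple points, and $u(x)=u(y)$
  for distinct interior points $x$ and $y$.  Join $x$ to $\partial D$ by an embedded
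  arc which meets the double point set only at $x$.  A thin neighborhood $H$ of this
  arc is a half-disc.  It is embedded by $u$, and $u(H)$ meets $K$ only in its base.
  Pushing across $u(H)$ carries $K$ to the boundary of $u(D \setminus H)$, and
  $D \setminus H$ is again moderately a union of discs.  Since $\dim D \geq 3$, cuts at
  moderately many separated double points can be made simultaneously along disjoint
  arcs.

  If $2k+2=n$, the double points are isolated.  Cutting once at each of them leaves an
  embedding, and undoing the push proves (i).  We prove (ii) in three steps.

  \emph{Making $u$ an immersion.}  Use polar coordinates $(x,t)$ on each disc.  We may
  assume that $u$ is a linear embedding for $t \leq t_0$, where $t_0$ is appreciable,
  and by Lemma \ref{lem:gp} that each $u(\cdot,t)$ with $t \geq t_0$ is a moderate
  immersion of $S^k$.  For $t \leq t_0$, choose constant orthonormal vectors $v_1$ and
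  $v_2$ normal to the flat disc.  Extend them by parallel transport in $t$ to normal
  fields of the immersions $u(\cdot,t)$.  Following Nash \cite{Nash}, add to $u$ the
  spiral
  $$\frac{a(t)}{\omega}\,(v_1\cos\omega t+v_2\sin\omega t),$$
  where $a$ rises on $[t_0/2,t_0]$ from $0$ to a constant larger than
  $1+\sup\lvert\partial_tu\rvert$.  For a large enough moderate $\omega$, this barely
  changes $\partial_xu$, and it leaves $\partial_tu$ with an appreciable component
  normal to the image of $\partial_xu$.  So $u$ becomes a moderate immersion.

  \emph{Simplifying the double curves.}  In general position there are no triple
  points, and the double points form circles and arcs.  At each end of a double arc,
  exactly one of its two preimages reaches $\partial D$.  Cut each circle once.  If one
  preimage of an arc now has both ends on $\partial D$, cut once in the other preimage.
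  After this, every preimage arc has exactly one end on $\partial D$.  By a push
  within $D$, shrink each of these arcs toward that end until it is nearly straight,
  and straighten it by a shear and a perturbation.  In the resulting parametrization of
  $D$, the preimage arcs lie on distinct radii.

  Let $J \subset D$ consist of these radii and the centers of the discs.  The two radii
  belonging to a double arc are identified along their outer segments in opposite
  directions.  Hence $u(J)$ is a graph whose vertices are the images of the centers and
  whose edges are smooth arcs.  Away from $J$ the map $u$ is an embedding.  So for any
  appreciable $\epsi$, a push along the other radii carries $u(D)$ into the
  $\epsi$-neighborhood of $u(J)$.

  \emph{Engulfing the graph.}  First move small balls around the vertices into the
  concentric ball $\frac12\beta$.  The remainder of each edge is an arc with ends in
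  $\frac12\beta$, and together with an arc in $\frac12\beta$ it bounds a moderate
  $2$-disc.  Since $n \geq 5$, these discs can be made embedded, disjoint, and disjoint
  from the rest of the graph.  Pushing across them carries $u(J)$, together with an
  appreciable neighborhood, into $\beta$.
\end{proof}

\section{Homotopy theory with polynomial bounds} \label{S:htpy}

\subsection{Linear algebra}

Write $\ZZ^*$ for the ultrapower of $\ZZ$ and $R \subset \ZZ^*$ for the ring of
moderate integers.  Greatest common divisors and B\'ezout coefficients of moderate
integers are moderate.  So a matrix of bounded size over $R$ can be put in column
echelon form by boundedly many invertible operations over $R$.  Consequently its kernel
over $\ZZ^*$ has a basis defined over $R$, and a linear system over $R$ which is
solvable over $\ZZ^*$ is solvable over $R$.  In particular, finitely presented
$R$-modules are closed under kernels, cokernels and extensions.

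A \emph{form} on an abelian group (as always, a sequence of groups) is a presentation
of bounded size with moderate entries.  Elements which can be written with moderate
coordinates are called \emph{moderate}.  Suppose a homomorphism between groups with
forms preserves moderate elements.  By the previous paragraph, its kernel, image and
cokernel inherit forms, and \emph{every moderate element of its image has a moderate
preimage}.

We need a nonabelian version of this last property.  Let $G$ be a sequence of groups,
and suppose that some subgroup of its ultraproduct has been designated as the moderate
elements.  We say that these are \emph{ample} if there is a subnormal series
$$G=G^0 \supseteq G^1 \supseteq \cdots \supseteq G^s=1$$
of bounded length, in which each $G^{l-1}/G^l$ is cyclic, with a generator $x_l$ all of
whose moderate powers are represented by moderate elements.  The moderate elements of a
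form are ample.  Ampleness passes to quotients, and it holds for $G$ if it holds for a
normal subgroup and for the image of the moderate elements in the quotient.

An action of $G$ on an abelian group $E$ is \emph{unipotent} if $I^\ell E=0$ for a
bounded $\ell$, where $I$ is the augmentation ideal.

\begin{lem} \label{lem:orbit}
  Suppose the moderate elements of $G$ are ample, and let $E$ be a group with a form.
  \begin{enumerate}[label={(\roman*)}]
  \item If a homomorphism $\ph:G \to E$ preserves moderate elements, then every
    moderate element of its image has a moderate preimage, and the moderate elements of
    its kernel are ample.
  \item Suppose $G$ acts unipotently on $E$, and that moderate elements of $G$ preserve
    moderate elements of $E$.  If moderate $v,w \in E$ lie in the same orbit, then
    $gv=w$ for a moderate $g$.  The moderate elements of the stabilizer of $v$ are
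    ample.
  \item If $G$ acts on a set of bounded size, then any two points in the same orbit are
    related by a moderate element.
  \end{enumerate}
\end{lem}
\begin{proof}
  Choose moderate representatives $g_l$ of the $x_l$.  They generate $G$.  Words of
  bounded length in them are moderate, which proves (iii).

  For (i), induct on $s$.  The subgroup $\ph(G^1)$ is generated by the moderate
  elements $\ph(g_2),\ldots,\ph(g_s)$, so $E/\ph(G^1)$ has a form.  Apply linear algebra
  to the map $t \mapsto t\ph(g_1)$ from $\ZZ$ to this quotient.  A moderate element of
  $\ph(G)$ is congruent to $t\ph(g_1)$ for some moderate $t$.  Subtract the image of a
  moderate representative of $x_1^t$, and apply the inductive hypothesis to what is
  left.  Similarly, the kernel of $t \mapsto t\ph(g_1)$ is generated by a moderate
  $t_0$, and every moderate power of $x_1^{t_0}$ has a moderate representative in
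  $\ker\ph$.  So the series $G^l \cap \ker\ph$ has the required property.

  For (ii), put $E_j=I^jE$.  Since $E_{j+1}=\sum_l(g_l-1)E_j$, each $E_j$ is generated
  by boundedly many moderate elements, and $E_j/E_{j+1}$ has a form.  Suppose that
  $w \equiv v$ modulo $E_j$, and that moderate elements are ample in the stabilizer $H$
  of $v$ modulo $E_j$.  Then $g \mapsto gv-v$ is a homomorphism $H \to E_j/E_{j+1}$
  whose image contains $w-v$.  By (i), we can move $w$ by a moderate element so that
  $w \equiv v$ modulo $E_{j+1}$, and moderate elements are ample in the stabilizer of
  $v$ modulo $E_{j+1}$.  The induction ends after $\ell$ steps.
\end{proof}

\subsection{Small models}

A \emph{small complex} is one built by attaching boundedly many cells along moderate
maps.  We realize it as a moderate complex by means of simplicial mapping cones, and we
also call a space small if it is moderately homotopy equivalent to such a complex.
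Cellular approximation holds moderately, because a moderate map from a complex of
dimension $q$ misses an appreciable ball in each cell of higher dimension.

Let $H_*^{\md}$ denote the homology of the complex of singular chains with moderately
many terms and moderate Lipschitz constants.  The usual proofs show that it is
invariant under moderate homotopy, satisfies excision, and can be computed from
simplicial chains with moderate coefficients.  For a small complex it is the cellular
homology with coefficients in $R$, and so it defines a form on the ordinary homology.
A moderate complex is \emph{tame} if it is moderately simply connected and each
$H_q^{\md}$ is a finitely presented $R$-module.

\begin{lem} \label{lem:Hur}
  Let $(X,Z)$ be a moderately $(k-1)$-connected pair of moderately simply connected
  complexes, $k \geq 2$.  Every class in $H_k^{\md}(X,Z)$ is represented by a moderate
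  map $(D^k,S^{k-1}) \to (X,Z)$.  If $H_k^{\md}(X,Z)=0$, then the pair is moderately
  $k$-connected.
\end{lem}
\begin{proof}
  There is a moderate map $\lambda:X \to X$, moderately homotopic to the identity rel
  $Z$, which sends the $k$-skeleton into $Z$ except for a small central disc in each
  $k$-simplex.  A moderate relative cycle is a sum of moderately many simplices
  $\sigma$.  Joining the discs $\lambda|_\sigma$ along paths in $Z$ proves the first
  claim.

  For the second, let $u:(D^k,S^{k-1}) \to (X,Z)$ be simplicial on a moderate
  subdivision.  Modulo $Z$, its chain is the boundary of a moderate chain.  After taking
  a connected sum with the boundaries of moderately many $(k+1)$-simplices, we may
  assume that its chain is zero modulo $Z$.  Then $\lambda u$ maps into $Z$ except on
  moderately many small discs, which pair off into mirror images.  If $k \geq 3$, join
  corresponding boundary points of paired discs by disjoint arcs.  Each arc maps to a
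  loop in $Z$, which we contract.  On a neighborhood of the two discs and the arc, the
  map can now be made symmetric under a reflection, and so it deforms rel boundary
  into $Z$.

  If $k=2$, cap off $u$ by a disc in $Z$.  The resulting sphere is homologous to a cycle
  in $Z$, which by the first claim is represented by a sphere in $Z$.  Subtracting this,
  we reduce to showing that a moderate sphere in $X$ whose chain is zero is moderately
  nullhomotopic.  Apply a map $\lambda$ which collapses the $1$-skeleton of $X$.  The
  sphere becomes constant outside of mirror pairs of small discs.  Shrink these, then
  slide them together and cancel them one pair at a time.  This is a concatenation of
  moderately many homotopies with a common moderate bound.
\end{proof}

\begin{lem} \label{lem:model}
  Let $A \to X$ be a moderate map from a small complex to a tame one, and fix $d$.  By
  attaching boundedly many cells to $A$, we can extend it to a moderately
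  $d$-connected map $Z \to X$.
\end{lem}
\begin{proof}
  First cone off the $1$-skeleton of $A$, so that $Z$ is moderately simply connected.
  Suppose $Z \to X$ is moderately $(k-1)$-connected.  By the long exact sequence,
  $H_k^{\md}(X,Z)$ is finitely generated over $R$.  Represent the generators by discs
  and attach the corresponding cells.  By Lemma \ref{lem:Hur}, the new map is moderately
  $k$-connected.
\end{proof}

\subsection{Homotopy groups}

Our one input from quantitative homotopy theory is the following.

\begin{thm}[Gromov, Manin] \label{thm:fixed}
  If $Y$ is a fixed simply connected finite complex, then $\pi_j^{\md}(Y)$ injects into
  $\pi_j(Y) \otimes \ZZ^*$ with image $\pi_j(Y) \otimes R$.
\end{thm}

Indeed, by \cite[Thm.~A(ii)]{Man}, a nullhomotopic $L$-Lipschitz map $S^j \to Y$ has a
$C(L+1)^2$-Lipschitz nullhomotopy.  By Gromov's estimate, proved in
\cite[\S3.3]{Man}, the class of an $L$-Lipschitz map has norm at most $C(L+1)^{2j}$.
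Conversely, moderate multiples of a fixed class have moderate representatives.  The
theorem also holds for a fixed torus, as one sees by lifting to the universal cover.

We extend this to varying targets by the Cartan--Serre method of killing homotopy
groups.  An algorithmic counterpart of the next result is proved in \cite{CKMVW}.

\begin{thm} \label{thm:Serre}
  If $X$ is tame, then $\pi_j^{\md}(X)$ injects into $\pi_j(X)$, and its image is the
  set of moderate elements of a form.
\end{thm}
\begin{proof}
  Fix $j$.  By Lemma \ref{lem:model} we may take $X$ to be small.  We use descending
  induction on $k \geq 2$, assuming that $X$ is moderately $(k-1)$-connected.  If $k>j$,
  both groups vanish.

  \emph{The statement holds for $\pi_k$.}  Since $X$ is a moderate retract of
  $X/X^{(k-1)}$, we may assume that its $k$-skeleton is a fixed wedge of $k$-spheres.
  The moderate classes of the wedge surject onto $\pi_k^{\md}(X)$.  If one of them is
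  trivial in $\pi_k(X)$, then it is a $\ZZ^*$-linear combination of the attaching maps
  of the $(k+1)$-cells, and therefore an $R$-linear combination.  By Theorem
  \ref{thm:fixed} for the wedge, it is moderately nullhomotopic in $X$.  This settles the
  case $k=j$, so suppose $k<j$.

  \emph{Homotopy fibers have small models.}  Let $K$ be a fixed, sufficiently high finite
  skeleton of $K(\ZZ^a,l)$, where $l \geq 2$.  By Theorem \ref{thm:fixed}, a moderate
  cellular $l$-cocycle on $X$ with values in $\ZZ^a$ is realized, cell by cell, by a
  moderate map $X \to K$.  Let $E$ be its homotopy fiber.  A map to $E$ consists of a map
  to $X$ and a nullhomotopy in $K$, and we call it moderate if both are.  The moderate
  homotopy groups then have the usual long exact sequence.  We claim that $E$ receives a
  moderate map from a small complex which is $d$-connected in both the moderate and the
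  ordinary sense, for $d=j+2$.

  By Theorem \ref{thm:fixed}, $\Omega K$ has such a model $F$, namely a fixed skeleton of
  $K(\ZZ^a,l-1)$.  Now induct on the cells of $X$.  If $X=X' \cup e^q$, then $E$ is the
  union of its parts over a neighborhood of $X'$ and over the interior of $e^q$.  These
  parts and their intersection are moderately equivalent to $E|_{X'}$, $\Omega K$ and
  $S^{q-1} \times \Omega K$.  The $d$-skeleton of $S^{q-1} \times F$ maps to $F$, and its
  map to $E|_{X'}$ lifts up to moderate homotopy to the model already built.  The double
  mapping cylinder of these two maps is small.  It is a $d$-connected model of $E$ by the
  gluing theorem \cite[Thm.~6.7.9]{tD}.  The proof of that theorem applies in the
  moderate sense too: subdivide a disc so finely that each simplex maps into one of the
  two parts, then lift over the simplices which map to both parts, and then over the
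  rest.

  \emph{Killing $\pi_k$.}  The group of cellular $k$-boundaries of $X$ has a moderate
  basis, say of size $b$.  The boundary map on $(k+1)$-cells is thus a moderate cocycle
  with values in $\ZZ^b$.  It represents the Bockstein of the fundamental class for the
  free resolution of $H_k(X)$ by boundaries and cycles.  Let $X_1$ be a small model of the
  fiber of the corresponding map.  Then $X_1$ is moderately $(k-1)$-connected, and
  $\pi_k(X_1)$ is isomorphic to the group of $k$-cycles, which is free.  The fundamental
  class of $X_1$ is therefore a moderate cocycle with values in some $\ZZ^a$.  Let $X_2$
  be a small model of the fiber of the map it defines.  Since the theorem holds for
  $\pi_k(X_1)$, the space $X_2$ is moderately $k$-connected.

  The map $\pi_{k+1}(X) \to \ZZ^b$ is zero, since the cocycle vanishes on cycles; by
  Theorem \ref{thm:fixed} it is zero on moderate homotopy groups as well.  So the long
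  exact sequences show that $X_2 \to X$ induces isomorphisms on both $\pi_j$ and
  $\pi_j^{\md}$.  The inductive hypothesis for $X_2$ completes the proof.
\end{proof}

\subsection{Obstruction theory} \label{S:obs}

By Theorem \ref{thm:Serre} and the five lemma, the relative moderate homotopy groups of a
moderate map $Y \to Y'$ between tame complexes are forms on the ordinary ones.  This has
two consequences.

First, if the map is $d$-connected, then it is moderately $d$-connected.

Second, suppose that in the relevant range of dimensions it has only one nonzero
relative homotopy group.  Consider a moderate lifting problem, up to homotopy, for a pair
$(X,A)$ with boundedly many relative cells.  If it has a solution, then it has a moderate
one.  Indeed, the obstruction cocycle of a moderate partial lift is moderate and is a
coboundary, so it is the coboundary of a moderate cochain.  Likewise, a lift which differs
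from a moderate lift by a moderate cohomology class has a moderate representative.

When there are several obstructions, we need Lemma \ref{lem:orbit}.

\begin{prop} \label{prop:sections}
  Let $X$ be a fixed finite complex.  Let $\mathcal{S}$ be either the space of maps from
  $X$ to a tame complex $Y$, or the space of sections of a fixed smooth bundle over $X$
  with compact simply connected fiber $Y$.  Then moderate elements in the same component
  of $\mathcal{S}$ are joined by a moderate path.  At a moderate basepoint, the classes of
  moderate loops are ample in $\pi_1(\mathcal{S})$.
\end{prop}
\begin{proof}
  Let $s_0$ and $s_1$ be the two elements, and let $\mathcal{S}_j$ be the corresponding
  space over the $j$-skeleton.  We induct on $j$.  A path from $s_0$ to $s_1$ in
  $\mathcal{S}_{j-1}$ has an obstruction in $C^j(X;\pi_j(Y))$ to being extended to such a
  path in $\mathcal{S}_j$.  This group has a form by Theorem \ref{thm:Serre}.  A moderate
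  path has a moderate obstruction, and it extends moderately if the obstruction vanishes.
  The obstruction is additive under concatenation, so on loops it gives a homomorphism
  $$\ph:\pi_1(\mathcal{S}_{j-1}) \to C^j(X;\pi_j(Y)).$$
  Since some path has obstruction zero, the obstruction of any moderate path lies in the
  image of $\ph$.  By Lemma \ref{lem:orbit}(i), a moderate loop cancels it.  Finally,
  $\pi_1(\mathcal{S}_j)$ is an extension of $\ker\ph$ by a quotient of
  $C^j(X;\pi_{j+1}(Y))$.  Moderate elements are ample in both, and those of $\ker\ph$
  have moderate lifts.
\end{proof}

\section{Comparing the complements} \label{S:compare}

Let $f_0,f_1:M \to \RR^n$ be isotopic moderate embeddings into the ball of radius $L$
about the origin, with $n \geq m+3$.  Let $B$ be the concentric ball of radius $4L$.  For
$j=0,1$, let $\nu_j$ be the normal bundle of $f_j$ and let $D_j$ be a tubular
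neighborhood, using the same small appreciable radius for both.  Put
$$A_j=\partial D_j \qquad\text{and}\qquad C_j=B \setminus \Int D_j.$$

\begin{thm} \label{thm:bordism}
  There are
  \begin{enumerate}[label={(\roman*)}]
  \item a moderate isometry $\nu_0 \cong \nu_1$ over the identity of $M$, which together
    with the identity of $\partial B$ identifies $\partial C_0$ with $\partial C_1$;
  \item a moderate cobordism $W$ rel boundary between $C_0$ and $C_1$, with a moderate
    stable framing;
  \item a moderate retraction $\rho:W \to C_1$ whose restriction to $C_0$ is a moderate
    homotopy equivalence.
  \end{enumerate}
\end{thm}

The given isotopy provides all of this without any bounds.  We will use it only to know
that certain pairs of points lie in the same orbit.

\subsection{Comparisons}

The spaces $C_j$ are tame.  Indeed, a moderate loop or pair of points in $C_j$ has a
moderate filling in $B$.  Since the codimension is at least $3$, Lemma \ref{lem:gp} moves
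the filling an appreciable distance from $f_j(M)$, and we can then push it radially out of
$D_j$.  The spaces $A_j$ and $D_j$ are small, since $\nu_j$ is moderately trivial over each
simplex of a fixed triangulation of $M$.  So by excision
$H_*^{\md}(B,C_j) \cong H_*^{\md}(D_j,A_j)$ is finitely presented, and hence so is
$H_*^{\md}(C_j)$.  For the purposes of obstruction theory, we replace $(C_j,A_j)$ by a
highly connected model from Lemma \ref{lem:model} without further comment.

By Alexander duality, the homology groups of $C_j$ do not depend on $i$ or $j$.  Since $B$
is contractible,
\begin{equation} \label{eq:MV}
  H_q(A_j) \cong H_q(C_j) \oplus H_q(D_j) \qquad\text{for } q \geq 1.
\end{equation}
In particular, $H_*(A_j) \to H_*(C_j)$ is a split surjection.  Dually, the coboundary
$H^{q-1}(A_j;\pi) \to H^q(C_j,A_j;\pi)$ is onto for any coefficient group $\pi$.

Let $\mathcal{I}$ be the space of fiberwise isometric linear maps $TM \to \RR^n$.  It is
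the space of sections of a fixed bundle whose fiber is a simply connected Stiefel manifold.
By polar decomposition, $df_j$ determines a moderate point of $\mathcal{I}$.  A piecewise
smooth path $\gamma$ in $\mathcal{I}$ from $df_a$ to $df_b$ has a normal bundle
$\nu_\gamma$ over $M \times [0,1]$.  Parallel transport gives an isometry
$\gamma_*:\nu_a \to \nu_b$.  The trivialization of $TM \oplus \nu_\gamma$ gives a stable
framing of the sphere bundle $S(\nu_\gamma)$, extending the framings which $A_a$ and $A_b$
inherit from $\RR^n$.

Given spaces $X_a \supset A_a$ and $X_b \supset A_b$, a \emph{comparison} from $X_a$ to
$X_b$ is a pair $(\gamma,g)$, where $\gamma$ is a path as above and $g:X_a \to X_b$ is a map
which restricts to $\gamma_*$ on $A_a$.  Comparisons can be composed, and we consider them
up to homotopy through comparisons.  A class is \emph{moderate} if it has a representative
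with both $\gamma$ and $g$ moderate.

We may assume that the isotopy $f_t$ takes place in the interior of $B$.  By isotopy
extension, it gives a comparison from $C_0$ to $C_1$ in which $\gamma_t$ is determined by
$df_t$, and $g$ is a diffeomorphism fixing $\partial B$.  We call this the \emph{classical
comparison}.

\subsection{Climbing the Postnikov tower}

Let $P_k^j \supset C_j$ be the $k$th Postnikov section of $C_j$, for $1 \leq k \leq n+1$.
Only its cells up to a fixed dimension will matter.  By Theorem \ref{thm:Serre}, we can
build it through any fixed dimension by attaching boundedly many cells along moderate maps,
and the result is tame.  A moderate map from $C_j$ to a Postnikov section of the same or
lower level extends moderately over these cells.  Let $T_k$ be the set of classes of
comparisons from $P_k^0$ to $P_k^1$, and $G_k$ the set of classes of comparisons from
$P_k^1$ to itself.

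\emph{Every such comparison is invertible.}  By \eqref{eq:MV}, $g$ is onto on $H_q$ for
$q \leq k+1$.  For $q \leq k$ the two homology groups are isomorphic and finitely generated,
so $g$ is an isomorphism on them.  By Whitehead's theorem, $g$ is a homotopy equivalence, and
so it has an inverse rel $A_j$.  By \S\ref{S:obs}, the inverse of a moderate comparison is
moderate.  Thus $G_k$ is a group, its moderate elements form a subgroup, and it acts simply
transitively on $T_k$.

\emph{The group $G_k$ acts unipotently on each homology and homotopy group of $P_k^1$.}  This
is an instance of an argument of Dror and Zabrodsky \cite{DZ}.  A loop in $\mathcal{I}$
induces an automorphism of $\nu_1$ which preserves the orientations of the fibers.  By the
Gysin sequence the action on $H_*(A_1)$ is unipotent, and therefore by \eqref{eq:MV} so is the
action on $H_q(P_k^1)$ for $q \leq k$.  Unipotence is preserved by subquotients, extensions,
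and the functors $\otimes$, Tor, Hom and Ext.  It is also preserved by
$\pi \mapsto H_q(K(\pi,l))$, as one sees by filtering $\pi$ and using the Serre spectral
sequence.  So if the action on $\pi_l$ is unipotent for $l<q$, then it is unipotent on all the
homology groups of $P_{q-1}^1$.  For $q \leq k$, the exact sequence
$$H_{q+1}(P_{q-1}^1) \to \pi_q(P_k^1) \to H_q(P_k^1)$$
then shows that it is unipotent on $\pi_q$.  The claim follows by induction.

\begin{prop} \label{prop:tower}
  For each $k$, the set $T_k$ contains a moderate element, and the moderate elements of $G_k$
  are ample.
\end{prop}
\begin{proof}
  For $k=1$ the Postnikov sections are contractible, and this is Proposition
  \ref{prop:sections} for $\mathcal{I}$.  Suppose it holds for $k-1$.  Use a moderate element
  of $T_{k-1}$ to identify $T_{k-1}$ with $G_{k-1}$, and $(D_0,A_0)$ with $(D,A)=(D_1,A_1)$.
  Then both $C_0$ and $C_1$ have $k$-connected maps to $P=P_{k-1}^1$ under $A$, which we treat
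  as inclusions.

  \emph{The $k$-invariants lie in a common group.}  Put $Q=P \cup_A D$ and $\pi=H_{k+1}(Q)$.
  Since $C_j \cup_A D$ is contractible, excision and the Hurewicz theorem give
  $$\pi \cong H_{k+1}(P,C_j) \cong \pi_{k+1}(P,C_j) \cong \pi_k(C_j)$$
  for both values of $j$.  These are isomorphisms of groups with forms.  The fundamental class
  in $H^{k+1}(P,C_j;\pi)$ thus restricts to a moderate class
  $$\kappa_j \in E=H^{k+1}(P,A;\pi),$$
  which is the $k$-invariant of $P_k^j \to P$ relative to $A$.

  An element $u=(\gamma,g)$ of $G_{k-1}$ acts on $Q$ by $g \cup \gamma_*$, hence on $\pi$.  It
  acts on $E$ through both the pair and the coefficients, by $u\kappa=u_*(g^{-1})^*\kappa$.  This
  action is unipotent, by the claim above together with the Mayer--Vietoris and universal
  coefficient sequences.  Moderate elements of $G_{k-1}$ preserve the form on $E$.

  \emph{The element $u$ lifts to $T_k$ if and only if $u\kappa_0=\kappa_1$.}  Suppose that it
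  lifts.  The lift is an equivalence $P_k^0 \to P_k^1$ over $g$, so it matches the fundamental
  classes of the pairs $(P,P_k^j)$.  The map it induces on their coefficient groups
  $H_{k+1}(P,P_k^j) \cong \pi$ is $u_*$, by naturality.  Hence $g^*\kappa_1=u_*\kappa_0$.
  Conversely, suppose this equation holds.  The only obstruction to lifting $g|_{C_0}$ to
  $P_k^1$ rel $A$ is the restriction of $g^*\kappa_1$ to $(C_0,A)$, and this vanishes because
  $\kappa_0$ comes from $(P,C_0)$.  If $u$ is moderate, then by \S\ref{S:obs} it has a moderate
  lift.

  The classical comparison shows that $\kappa_0$ and $\kappa_1$ lie in the same orbit.  By Lemma
  \ref{lem:orbit}(ii), they are related by a moderate $u$, which lifts to a moderate element of
  $T_k$.

  \emph{Ampleness.}  The same argument shows that the image of $G_k \to G_{k-1}$ is the stabilizer
  of $\kappa_1$.  Its moderate elements are ample by Lemma \ref{lem:orbit}(ii), and they have
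  moderate lifts.  An element of the kernel is represented by a constant path and a self-map of
  $P_k^1$ over $P$ and under $A$.  Such a map is fiberwise translation by a class
  $$c \in H^k(P_k^1,A;\pi)=H^k(C_1,A;\pi).$$
  This group is a quotient of $H^{k-1}(A;\pi)$, so every self-map under $A$ acts trivially on it.
  Therefore composing translations adds their classes, and the kernel is a quotient of
  $H^k(C_1,A;\pi)$.  Moderate classes give moderate maps, by \S\ref{S:obs}.  So moderate elements
  are ample in the kernel, and hence in $G_k$.
\end{proof}

\subsection{The cobordism}

\begin{proof}[Proof of Theorem \ref{thm:bordism}]
  Since $C_j$ has dimension $n$, the sets $T_{n+1}$ and $G_{n+1}$ consist of the classes of
  comparisons between the $C_j$ themselves.  We make two more corrections.

  \emph{The outer sphere.}  A moderate element of $T_{n+1}$ sends $\partial B$ to a moderate class
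  in $\pi_{n-1}(C_1)$.  The classical comparison shows that this class lies in the
  $G_{n+1}$-orbit of $[\partial B]$.  By Lemma \ref{lem:orbit}(ii), some moderate comparison
  preserves $[\partial B]$.  By Theorem \ref{thm:Serre}, we can deform it moderately to be the
  identity on $\partial B$.

  Let $T'$ and $G'$ denote the classes of comparisons which are the identity on $\partial B$, up
  to homotopy rel $\partial B$.  The group $G'$ acts simply transitively on $T'$.  It is an
  extension of the stabilizer of $[\partial B]$ in $G_{n+1}$ by a quotient of
  $\pi_1(\Map(\partial B,C_1))$, where a loop acts by being spread over a collar of $\partial B$.
  By Lemma \ref{lem:orbit}(ii) and Proposition \ref{prop:sections}, the moderate elements of $G'$
  are ample.

  \emph{The bordism class.}  Consider pairs $(V,v)$, where $V$ is a stably framed compact
  $n$-manifold whose framed boundary is $\partial C_j$, and $v:V \to C_j$ is the identity on the
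  boundary.  Let $\Theta_j$ be the set of their bordism classes rel boundary, and let $\theta_j$
  be the class of $(C_j,\id)$.  Gluing to $-C_j$ embeds $\Theta_j$ in
  $\Omega_n^{\mathrm{fr}}(C_j)$.  The homology of $C_j$ is independent of $i$ and vanishes in
  degree $n$.  So by the Atiyah--Hirzebruch spectral sequence, $\Theta_j$ has bounded size.

  An element $(\gamma,g)$ of $T'$ defines a map $\Theta_0 \to \Theta_1$: attach the framed collar
  $S(\nu_\gamma)$ and compose with $g$.  In the same way $G'$ acts on $\Theta_1$, and these
  operations are compatible with composition.  The classical comparison takes $\theta_0$ to
  $\theta_1$, because the complement of the trace of the isotopy is a framed bordism.  By Lemma
  \ref{lem:orbit}(iii), some moderate $(\gamma,g) \in T'$ also takes $\theta_0$ to $\theta_1$.
  We use $\gamma_*$ as the isometry in (i).

  It follows that the moderate, stably framed closed manifold
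  $$X=C_0 \cup S(\nu_\gamma) \cup (\partial B \times [0,1]) \cup C_1$$
  is nullbordant over $C_1$, where the map $X \to C_1$ is $g$ on $C_0$ and the identity on $C_1$.
  Embed $X$ moderately in $S^{n+q}$, with a moderate normal framing, for a large fixed $q$.  The
  Pontryagin--Thom construction gives a moderate nullhomotopic map
  $$S^{n+q} \to (C_1 \times D^q)/(C_1 \times \partial D^q).$$
  The target is tame, so by Theorem \ref{thm:Serre} there is a moderate nullhomotopy.  Near the
  preimage of $C_1 \times 0$, smooth its $D^q$-component and make it moderately transverse to $0$.
  The preimage of $0$ is then a moderate framed manifold $W$ with boundary $X$, and the
  $C_1$-component is the retraction $\rho$.
\end{proof}

\section{Surgery outside a ball} \label{S:surgery}

\begin{thm} \label{thm:surgery}
  Let $C_0$ and $C_1$ be moderately simply connected moderate domains in $\RR^n$, $n \geq 5$, with
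  identified boundaries.  Suppose there are $W$ and $\rho$ as in Theorem \ref{thm:bordism}.  Then
  for any round ball $\beta \subset \Int C_1$ of appreciable radius, there is a moderate embedding
  $$\Psi:C_1 \setminus \Int\beta \to C_0$$
  which agrees with the given identification on a collar of $\partial C_1$.
\end{thm}

The first step is surgery below the middle dimension \cite{KM}, carried out on handles.  For even
$n$, the last step is a cancellation argument of the kind used by Kreck \cite{Kre}.

\begin{proof}
  Present $W$ as a handlebody on $C_1$ using Lemma \ref{lem:handles}.  Read backward, this is a
  presentation on $C_0$.  Composing $\rho$ with a moderate homotopy inverse of $\rho|_{C_0}$ gives,
  after a homotopy, a moderate retraction to $C_0$.  So the two ends play symmetric roles.

  \subsubsection*{The lowest handles are trivial}
  Suppose that there are no handles of index less than $q$, and that $2q \leq n$.  Applying $\rho$
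  to the cores of the $q$-handles gives a moderate nullhomotopy of their attaching spheres in $C_1$.
  By Lemma \ref{lem:engulf}(i), it is moderately homotopic rel boundary to a family of disjoint
  embedded discs.  Each disc and the corresponding core form a $q$-sphere on which $\rho$ is
  moderately nullhomotopic.  The union of the collar and the $q$-handles is thus a boundary
  connected sum
  \begin{equation} \label{eq:sum}
    (C_1 \times [0,1]) \mathbin{\natural} E_1 \mathbin{\natural} \cdots \mathbin{\natural} E_s,
  \end{equation}
  where $E_l$ is a disc bundle of rank $c=n+1-q$ over the $l$th sphere.  (For $q=0$, the sphere
  consists of the center of a $0$-handle and a point of $C_1$.)

  The stable framing of $W$ gives a moderate stable trivialization of $E_l$, and so a moderate map
  from $S^q$ to a fixed $(c-1)$-connected Stiefel manifold.  Since $c>q$, this map is moderately
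  nullhomotopic by Theorem \ref{thm:fixed}.  As in \cite[Lemmas 3.5 and 6.2]{KM}, the nullhomotopy
  yields a moderate trivialization $E_l \cong S^q \times D^c$ for which the stable framing extends
  moderately over the trace of the surgery.

  \subsubsection*{Below the middle dimension}
  Suppose that all indices lie in $[q,n+1-q]$ and that $2q<n$.  In \eqref{eq:sum}, replace each
  $E_l$ by $D^{q+1} \times S^{n-q}$, which has the same boundary.  Both the stable framing and $\rho$
  extend moderately over the new pieces.  The effect is to exchange each $q$-handle for an
  $(n-q)$-handle.  Sort the handles again, and do the same from the other end.  This exchanges each
  $(n+1-q)$-handle for a $(q+1)$-handle.  Now all indices lie in $[q+1,n-q]$.  Starting from $q=0$,
  after boundedly many rounds all indices lie in $[r,n+1-r]$, where $r=\lceil n/2 \rceil \geq 3$.

  \subsubsection*{The case $n=2r-1$}
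  There are only $r$-handles.  Their attaching spheres have dimension $r-1$, and $\rho$ provides a
  moderate nullhomotopy of them in $C_1$.  By Lemma \ref{lem:engulf}(ii), after a moderate
  diffeomorphism and after thinning the handles, we may assume that they are attached inside
  $\beta$.  Then $C_1 \setminus \Int\beta$ is untouched by the surgeries, so it embeds in $C_0$.

  \subsubsection*{The case $n=2r$}
  There are only handles of index $r$ and $r+1$.  Let $N$ be the level between the two layers.
  Applying \eqref{eq:sum} from each end gives moderate diffeomorphisms rel boundary
  $$N \cong C_1 \mathbin{\#} s_1(S^r \times S^r) \cong C_0 \mathbin{\#} s_0(S^r \times S^r),$$
  and $\rho$ is nullhomotopic on all of the added summands.  Engulf the balls along which the first
  connected sum is taken.  Then $N=(C_1 \setminus \Int\beta) \cup U$, where
  $U=\beta \mathbin{\#} s_1(S^r \times S^r)$.  By general position, $N$ and $U$ are moderately simply
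  connected.  Let $e_l$ and $h_l$ be the two standard spheres in the $l$th summand of the second
  decomposition.  Surgery on the $e_l$ turns $N$ into $C_0$.

  The kernel of $\rho_*:H_r(N) \to H_r(C_1)$ is $H_r(U)$, so it contains the classes $[h_l]$.  Their
  coordinates in the standard basis of $H_r(U)$ are intersection numbers of moderate cycles, and so
  are moderate.  Hence these classes are represented by moderate maps of spheres to $U$.  Their mutual
  intersection numbers vanish, so by Lemma \ref{lem:Whitney}(i) they are represented by a moderately
  embedded family of disjoint spheres $h'_l \subset U$.

  We claim that $h'_l$ has trivial normal bundle.  No estimates are involved here.  The map
  $\rho:N \to C_1$ is $r$-connected, and it is onto on $\pi_{r+1}$ and $H_{r+1}$.  By the relative
  Hurewicz theorem, its kernels on $\pi_r$ and $H_r$ are isomorphic.  Both $h_l$ and $h'_l$ lie in the
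  kernel on $\pi_r$, so they are homotopic.  By the Smale--Hirsch theorem, homotopic immersions of
  $S^r$ in $N$ become regularly homotopic after adding kinks.  The number of kinks, in $\ZZ$ or $\ZZ/2$
  according to the parity of $r$, is the difference of their self-intersection numbers, which here is
  zero.  This proves the claim.  By Theorem \ref{thm:fixed}, applied to an oriented Grassmannian, the
  normal bundle has a moderate trivialization.

  We have $e_l \cdot h'_{l'}=\delta_{ll'}$.  By Lemma \ref{lem:Whitney}(ii), we can move the $e_l$ by a
  moderate diffeomorphism so that this holds geometrically; this does not change the result of surgery
  on them.  Now the wedges $e_l \cup h'_l$ have disjoint neighborhoods, each a moderate copy of
  $S^r \times S^r$ minus a disc, in which $e_l$ has its given framing.  Surgery on either sphere turns
  this fixed model into a disc, rel boundary.  Hence surgery on the $h'_l$ also turns $N$ into a
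  manifold moderately diffeomorphic to $C_0$.  But these surgeries take place inside $U$, and so they
  leave $C_1 \setminus \Int\beta$ untouched.
\end{proof}

\section{Applications} \label{S:apps}

\subsection{Isotopies}

\begin{proof}[Proof of Theorem \ref{thm:A}]
  If the theorem fails, then for each $i$ there is a pair of isotopic embeddings of complexity at most
  $L_i$ for which the conclusion fails with $p=i$.  It is enough to construct, for this sequence of
  pairs, an ambient isotopy with moderate support and with moderate first and second derivatives, the
  same holding for its inverse.

  First we control the higher derivatives.  Let $f$ be one of the embeddings, and let $f'$ be its
  mollification at a small appreciable scale $\delta$.  Then $f'$ is a moderate embedding,
  $\lVert f'-f \rVert_{C^1}=O(\delta L)$, and $\lVert f' \rVert_{C^2}=O(L)$.  So $f'$ has a tubular
  neighborhood whose radius, and the Lipschitz constant of whose projection $\varpi$ to $M$, are
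  controlled independently of $\delta$.  For a cutoff $\chi$ on this neighborhood and small enough
  $\delta$, the maps
  $$x \mapsto x+t\chi(x)(f-f')(\varpi(x))$$
  form an ambient isotopy from $f'$ to $f$ with the required bounds.  We may therefore assume that $f_0$
  and $f_1$ are moderate embeddings into the ball of radius $L$.

  Let $\beta$ be the ball of radius $L/2$ about $(-3L,0,\ldots,0)$.  Theorems \ref{thm:bordism} and
  \ref{thm:surgery} give a moderate embedding $\Psi:C_1 \setminus \Int\beta \to C_0$.  Extend it over
  $D_1$ by the isometry of normal bundles, and by the identity outside $B$.  We obtain an embedding
  $$\Psi:\RR^n \setminus \Int\beta \to \RR^n$$
  which is moderate on $B \setminus \Int\beta$, is the identity outside $B$, and satisfies
  $\Psi \circ f_1=f_0$.

  Fix a compactly supported isotopy of the open half-space $\{x_1>-2\}$ which starts at the identity and
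  carries the unit ball outside the ball of radius $4$.  Let $\sigma_t$ be its conjugate by scaling by
  $L$.  The support of $\sigma_t$ lies in the interior of the domain of $\Psi$.  Hence
  $\Psi\sigma_t\Psi^{-1}$ extends by the identity to a moderate isotopy of $\RR^n$.  Put
  $$\Phi_t=\sigma_t^{-1} \circ (\Psi\sigma_t\Psi^{-1}).$$
  Then $\Phi_0=\id$.  Since $\sigma_1f_1(M)$ lies outside $B$, where $\Psi$ is the identity,
  $$\Phi_1f_0=\sigma_1^{-1}\Psi\sigma_1f_1=\sigma_1^{-1}\sigma_1f_1=f_1.$$
  The isotopy $\Phi_t$ and its inverse are moderate and are supported in a ball of radius $O(L)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:discs}]
  If $f$ is trivial, apply Theorem \ref{thm:A} to $f$ and a fixed standard link, and pull back the flat
  spanning discs by $\Phi_1$.  If $f$ is split, then it is isotopic to the embedding obtained by
  translating one of the two sublinks a distance $10L$.  This has complexity $O(L)$ and is split by a
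  round sphere, which we pull back in the same way.
\end{proof}

\subsection{Homotopies}

\begin{proof}[Proof of Theorem \ref{thm:B}]
  Consider a sequence of targets $Y$ satisfying the hypotheses with constants $L_i$.  It is a moderate
  complex, and by (i) it is moderately simply connected.  By (ii), $H_*^{\md}(Y)$ is the homology of a
  complex of free $R$-modules of bounded rank.  So $Y$ is tame, and Proposition \ref{prop:sections} shows
  that homotopic moderate maps $X \to Y$ are moderately homotopic.
\end{proof}

\end{document}
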